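\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\sch}{/\!\!/}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{TheoremIntro}{Theorem}
\newtheorem{CorollaryIntro}[TheoremIntro]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}{Question}

\title[Commensurators of lattices in simple groups]{Cocompact lattices in simple totally disconnected groups are determined by their commensurator}
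\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple totally disconnected locally compact group acting geometrically on a CAT(0) space or on a hyperbolic space, or a finite product of such groups. We prove that two cocompact lattices of $G$ with the same dense commensurator are commensurable. For cocompact lattices in these groups, this answers a question asked by Bass and Kulkarni for trees and by Le Boudec and Reid in general. Nothing is assumed about the compact open subgroups of $G$ or about congruence completions. When $G$ has property (T) no geometric assumption is needed, and every dense commensurated subgroup of the commensurator virtually contains the lattice. The main tool is a multiplicative ergodic theorem for random walks in an arbitrary totally disconnected group.
\end{abstract}

\maketitle

\section{Introduction}

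Two subgroups of a group are \textbf{commensurable} if their intersection is of finite index in both. The \textbf{commensurator} $\Comm_G(\Gamma)$ of a subgroup $\Gamma \leq G$ is the stabilizer of its commensurability class under conjugation, and $\Gamma$ is \textbf{commensurated} in $G$ if this is all of $G$. Among irreducible lattices in center-free semisimple Lie groups without compact factors, Margulis showed that the arithmetic ones are those with a dense commensurator \cite{Mar}. Such a commensurator is essentially the group of rational points of an algebraic group, and the lattice is recovered from it as the group of integral points.

Totally disconnected locally compact (tdlc) groups supply many dense commensurators with no algebraic group behind them. Examples include cocompact tree lattices \cite{BK,Liu}, graph products of finite groups acting on right-angled buildings \cite{Hag,KT}, and the lattices cut out in one factor by an irreducible lattice in a product, such as those of Burger and Mozes \cite{BMb}. These commensurators have some of the rigidity of rational points \cite{LMZ,Sha,CS}, although their structure can be quite different \cite{LB}. Can the lattice still be recovered?

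\begin{Question}\label{q}
Suppose that two lattices of a locally compact group have the same dense commensurator. Must they be commensurable?
\end{Question}

Bass and Kulkarni asked this for cocompact tree lattices \cite{BK}. Le Boudec and Reid recently formulated the general question and solved the original one \cite{LBR}. Given a finitely generated cocompact lattice $\Gamma$ of a tdlc group $G$ and a dense subgroup $C$ with $\Gamma \leq C \leq \Comm_G(\Gamma)$, they prove two criteria. Both assume that $G$ is close to simple, and both have a further hypothesis of a local nature. In the first, the compact open subgroups of $G$ are not topologically finitely generated. In the second, the congruence completion of $\Gamma$ involves infinitely many primes and has few normal subgroups; in applications this is checked through the congruence subgroup property. Each criterion implies that all finitely generated commensurated subgroups of $C$ are virtually contained in $\Gamma$. So neither can apply when $C$ is itself finitely generated, as for Burger--Mozes lattices, or when $C$ is the group of rational points of an algebraic group.

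In this paper we show that, for Question \ref{q}, local hypotheses can be dispensed with altogether.

\bigskip

\textbf{Results.} We call a compactly generated tdlc group $G$ \textbf{almost simple} if it has a closed cocompact normal subgroup $G^+$ that is non-discrete, topologically simple, and contained in every non-trivial closed normal subgroup of $G$. We call $G$ \textbf{semisimple} if it is a finite direct product of almost simple groups, its \textbf{factors}. An action is \textbf{geometric} if it is isometric, continuous, proper and cocompact.

\begin{TheoremIntro}\label{thm-main}
Let $G$ be a semisimple tdlc group, each factor of which acts geometrically on a proper geodesic metric space that is CAT(0) or Gromov hyperbolic. Let $\Gamma$ be a cocompact lattice of $G$, and let $C$ be a dense subgroup with $\Gamma \leq C \leq \Comm_G(\Gamma)$. Then every commensurated subgroup of $C$ that is a cocompact lattice of $G$ is commensurable with $\Gamma$.
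\end{TheoremIntro}

\begin{CorollaryIntro}\label{cor-main}
Let $G$ be as in Theorem \ref{thm-main}. Two cocompact lattices of $G$ with the same dense commensurator are commensurable. In particular a dense commensurator of a cocompact lattice is its own normalizer in $G$.
\end{CorollaryIntro}

The theorem applies to every almost simple group acting geometrically on a locally finite tree, building or CAT(0) cube complex. It thus gives a single proof for automorphism groups of regular trees, for all boundary $2$-transitive closed subgroups of these, for the simple groups acting on right-angled buildings, and for adjoint simple algebraic groups over $\mathbb{Q}_p$. It also has the following consequence for lattices in products: one factor determines the other.

\begin{CorollaryIntro}\label{cor-products}
Let $G$ be as in Theorem \ref{thm-main}, and let $\Lambda$ be a dense subgroup of $G$. For $i=1,2$ let $\Lambda \to E_i$ be a homomorphism with dense image to a tdlc group, such that $\Lambda$ embeds diagonally as a cocompact lattice of $G \times E_i$. Then there are compact normal subgroups $W_i$ of $E_i$ and an isomorphism $E_1/W_1 \to E_2/W_2$ compatible with the maps from $\Lambda$.
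\end{CorollaryIntro}

Geometry enters the proof only to show that the two lattices have a large intersection. The rest holds in every semisimple group.

\begin{TheoremIntro}\label{thm-intersection}
Let $\Gamma,\Gamma'$ be cocompact lattices of a semisimple tdlc group $G$, both contained and commensurated in a dense subgroup $C$. If $\Gamma \cap \Gamma'$ has infinite image in each factor of $G$, then $\Gamma$ and $\Gamma'$ are commensurable.
\end{TheoremIntro}

In the presence of property (T) we need neither geometry nor discreteness of the second subgroup.

\begin{TheoremIntro}\label{thm-T}
Let $G$ be a semisimple tdlc group with property (T). Let $\Gamma$ be a cocompact lattice of $G$, and let $C$ be a dense subgroup with $\Gamma \leq C \leq \Comm_G(\Gamma)$. If $H$ is a commensurated subgroup of $C$ whose closure in $G$ is cocompact or of finite covolume, then $\Gamma$ is virtually contained in $H$.
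\end{TheoremIntro}

For normal $H$ this is a case of the normal subgroup theorem of Creutz and Shalom \cite{CS}. The passage from normal to commensurated subgroups is the subject of the Margulis--Zimmer conjecture, which has been approached through the unipotent elements of non-uniform arithmetic groups \cite{SW,SVW}. Theorem \ref{thm-T} uses no algebraic structure.

We do not settle Question \ref{q} completely. The lattice $\Gamma$ is always cocompact, and the second lattice may be non-uniform only in Theorem \ref{thm-T}. Also, the results of \cite{LBR} cover finitely generated commensurated subgroups that are not lattices, and groups $G$ with infinite discrete quotients. Theorem \ref{thm-main} does not recover those parts of their work.

\medskip

We now describe the proof. Let $\Gamma'$ be the second lattice and $L$ the completion of $C$ with respect to $\Gamma'$. We must show that $\Gamma$ is relatively compact in $L$, a group about which nothing is known in advance. The main tool, Theorem \ref{thm-MET}, holds for arbitrary $L$. It attaches to each path of a random walk in $L$ a closed subgroup, which depends equivariantly on the path and which computes the rate at which the walk distorts compact open subgroups. For the powers of one element, the corresponding statement follows from work of M\"oller \cite{Mol} and Baumgartner--Willis \cite{BW} on the scale and contraction groups.

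We apply this theorem twice. For a random walk in $\Gamma$ the rate vanishes, and a counting argument shows that $\Gamma \cap \Gamma'$ is infinite. It follows that $\Gamma\Gamma'$ is essentially a group, whose completion has property (T). We then run a random walk in the intersection of this group with a compact open subgroup of $G$. Its rate also vanishes, which is compatible with property (T) only if the lattices are commensurable.

Several ingredients come from earlier work. The use of the discrete residual to produce normal subgroups is taken from \cite{LBR}. The canonical harmonic forms of \S\ref{sub-forms} go back to Shalom \cite{Sha}. Proposition \ref{prop-cocompact} combines an idea of Fisher, Mj and van Limbeek \cite{FMvL} with Margulis' strategy for normal subgroup theorems, as developed in \cite{BS,CS}. Definition \ref{def-paradox} is a variant of proper proximality \cite{BIP}.

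\bigskip

\noindent\textbf{Organization.} Section \ref{sec-prelim} collects background. The ergodic theorem and two vanishing criteria are proved in Section \ref{sec-MET}. Section \ref{sec-intersection} contains the counting argument, and Section \ref{sec-proofs} the proofs of Theorems \ref{thm-main}, \ref{thm-intersection} and \ref{thm-T}. Section \ref{sec-applications} treats the corollaries and examples.

\bigskip

\noindent\textbf{Notation.} A subgroup is virtually contained in another if one of its finite index subgroups is contained in it. For an open subgroup $P$ and a compact subgroup $Q$ of a tdlc group, we write
\[ (P \mid Q) = \log\, [Q : Q \cap P]. \]

\section{Preliminaries}\label{sec-prelim}

\subsection{On the discrete residual}

The \textbf{discrete residual} $\Res(J)$ of a tdlc group $J$ is the intersection of its open normal subgroups. We use the following theorem (\cite[Corollary 4.1]{CM}, \cite[Theorem 2.1]{LBR}). If $J$ is compactly generated and $\Res(J)$ is discrete, then $\Res(J)$ is trivial and $J$ has arbitrarily small compact open normal subgroups.

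\begin{Lemma}\label{lem-res}
Let $J$ be a compactly generated tdlc group and $R=\Res(J)$.
\begin{enumerate}
\item\label{res-SIN} The group $J/R$ has a compact open normal subgroup.
\item\label{res-gen} The group $R$ is generated by its compact subgroups.
\item\label{res-fix} In a continuous unitary representation of $J$, the group $R$ fixes every vector whose orbit under some dense subgroup of $J$ is finite.
\item\label{res-normal} Every open subgroup of finite index in $J$ has discrete residual $R$. If $J$ is closed in a tdlc group $L$ and commensurated by a dense subgroup of $L$, then $R$ is normal in $L$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (\ref{res-SIN}), apply the theorem to $J/R$. The compact subgroups of $R$ generate a subgroup $R_1$ that is open in $R$ and normal in $J$. Then $\Res(J/R_1)=R/R_1$ is discrete, hence trivial, which gives (\ref{res-gen}). In (\ref{res-fix}) the $J$-orbit is finite too, so an open normal subgroup fixes the vector. Statement (\ref{res-normal}) follows from \cite[Lemma 2.2]{LBR}, since the normalizer of $R$ is closed.
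\end{proof}

\subsection{Semisimple groups}

For a semisimple group $G = G_1 \times \dots \times G_k$ we put $G^+ = \prod G_i^+$.

\begin{Lemma}\label{lem-ss}
The group $G$ is second countable and its factors are non-compact. A closed normal subgroup of $G$ with non-trivial image in each factor contains $G^+$. Every continuous homomorphism from $G^+$ to a Lie group or to a Hilbert space is trivial.
\end{Lemma}

\begin{proof}
Being non-discrete and topologically simple, $G_i^+$ is neither compact nor abelian. Hence $G_i$ has trivial center and no non-trivial compact normal subgroup. So $G_i$ acts faithfully on its countable set of cosets of a compact open subgroup, and is second countable. If a closed normal subgroup has non-trivial image in $G_i$, then taking commutators shows that it meets $G_i$ non-trivially, so it contains $G_i^+$. A homomorphism as in the last statement has open kernel, and $G^+$ has no proper open normal subgroup.
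\end{proof}

\subsection{Completions}

Let $H$ be a commensurated subgroup of a countable group $C$. The \textbf{completion} $L=C \sch H$ is the closure of the image of $C$ in $\mathrm{Sym}(C/H)$; see \cite[\S3]{SW}. It is a second countable tdlc group. The natural map $\rho : C \to L$ has dense image, and the stabilizer $K$ of the coset $H$ is a compact open subgroup with $\rho^{-1}(K)=H$. A subgroup of $C$ is virtually contained in $H$ if and only if its image in $L$ is relatively compact.

Now let $L$ be any tdlc group and $K$ a compact open subgroup. For $x \in L$ put $\ell(x) = (xKx^{-1} \mid K)$. This function is subadditive. If $L = C \sch H$, then $e^{\ell(\rho(c))} = [H : H \cap cHc^{-1}]$. By a theorem of Schlichting and Bergman--Lenstra \cite{Sch,BL}, a subgroup of $L$ on which $\ell$ is bounded normalizes a compact open subgroup.

\begin{Lemma}\label{lem-conj}
Let $\rho : S \to L$ be a homomorphism whose image lies in the kernel of the modular function, and let $\pi$ be the unitary representation of $S$ on $L^2(L)$ by conjugation.
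\begin{enumerate}
\item\label{conj-inv} If $\pi$ has a non-zero invariant vector, then $\ell$ is bounded on $\rho(S)$.
\item\label{conj-almost} If $\pi$ has almost invariant vectors, then for every symmetric finitely supported probability measure $\mu$ on $S$,
\[ \lim_{n \to \infty} \Big( \sum_{s \in S} \mu^{*2n}(s)\, e^{-\ell(\rho(s))} \Big)^{1/2n} = 1. \]
\end{enumerate}
\end{Lemma}

\begin{proof}
A left coset of $K$ and a left coset of $xKx^{-1}$ are either disjoint or meet in a left coset of $K \cap xKx^{-1}$. So for each $\eta \in C_c(L)$ there is a constant $c_\eta$ such that
\[ |\langle \pi(s)\eta,\eta\rangle| \leq c_\eta\, e^{-\ell(\rho(s))} \qquad (s \in S). \]
For (\ref{conj-inv}), take $\eta$ close to an invariant unit vector, so that the left side is always at least $1/2$. In (\ref{conj-almost}) the self-adjoint operator $\pi(\mu)$ has norm $1$. By the spectral theorem this norm is the supremum over $\eta \in C_c(L)$ of $\lim_n \langle \pi(\mu)^{2n}\eta,\eta\rangle^{1/2n}$, and the claim follows.
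\end{proof}

\subsection{Graphs and random walks}\label{sub-graphs}

Let $\Lambda$ be a countable group and $A$ a commensurated subgroup. A \textbf{graph for $(\Lambda,A)$} is an infinite, connected, regular, locally finite graph $Z$ on which $\Lambda$ acts, in such a way that $A$ has finite vertex stabilizers and finitely many orbits of vertices. We will use two examples. In both, $\Gamma$ is a cocompact lattice of a non-compact compactly generated tdlc group $G$, and $U$ is a compact open subgroup of $G$.

\begin{enumerate}
\item[(a)] A \textbf{Cayley--Abels graph} of $G$ is a connected locally finite $G$-invariant graph with vertex set $G/U$. It is a graph for $(C,\Gamma)$ whenever $C$ is countable and $\Gamma \leq C \leq \Comm_G(\Gamma)$.
\item[(b)] Let $\Gamma \leq \Lambda \leq \Comm_G(\Gamma)$ and $A = \Lambda \cap U$, a commensurated subgroup of $\Lambda$. The stabilizers of $A$ on $\Lambda/\Gamma$ are finite because $\Gamma$ is discrete. There are finitely many orbits because $A \backslash \Lambda/\Gamma$ injects into the finite set $U \backslash G/\Gamma$. Suppose $\Lambda$ is generated by a finite set $S$ and $\Lambda/\Gamma$ is infinite. Joining $\lambda\Gamma$ to $\lambda s\Gamma$ for all $\lambda \in \Lambda$ and $s \in S \setminus \Gamma$ then makes $\Lambda/\Gamma$ a graph for $(\Lambda,A)$.
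\end{enumerate}

Let $Z$ be a graph for $(\Lambda,A)$. We write $\Omega$ for the space of paths $\omega=(z_n)_{n \geq 0}$ in $Z$, $\sigma$ for the shift on $\Omega$, and $\Prob_z$ for the law of the simple random walk from $z$. Fix representatives $X$ for the $A$-orbits of vertices. Let $\Prob = \sum_{x \in X} m(x)\Prob_x$, where $m$ is the probability measure with $m(x)$ proportional to $1/|A_x|$, and let $\E$ be the corresponding expectation. The walk is \textbf{reversible} and \textbf{stationary} in the following sense. For bounded $A$-invariant Borel functions $F$, on pairs of vertices and on $\Omega$ respectively,
\[ \E\, F(z_0,z_n) = \E\, F(z_n,z_0) \qquad \text{and} \qquad \E\, F(\sigma\omega) = \E\, F(\omega). \]
The first identity is obtained by counting $A$-orbits of pairs in two ways, and the second follows from it.

A function on $Z$ is \textbf{harmonic} if its value at each vertex is the mean of its values at the neighbours. In example (a), let $H \leq G$ have closure that is cocompact or of finite covolume. Then every bounded $H$-invariant harmonic function is constant. Indeed, it descends to an irreducible Markov chain on $\overline{H} \backslash Z$ with a finite stationary measure, and such a chain is recurrent.

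\subsection{Harmonic forms}\label{sub-forms}

We use the following theorem \cite[Theorem 6.1]{Sha}. If every continuous affine isometric action of a second countable compactly generated locally compact group on a real Hilbert space has almost fixed points, uniformly on compact sets, then the group has property (T).

Let $Z$ be a graph for $(\Lambda,A)$. Let $\alpha$ be an affine isometric action of $A$ on a real Hilbert space $\Hi$, with linear part $\pi$. A \textbf{form} is a $\pi$-equivariant antisymmetric map $\theta$ from the oriented edges of $Z$ to $\Hi$. Forms make up a Hilbert space, with $\|\theta\|^2 = \E\,\|\theta(z_0,z_1)\|^2$.

Since finite groups have fixed points, $\alpha$-equivariant maps $f: Z \to \Hi$ exist. Their differentials $df(z,z') = f(z')-f(z)$ make up an affine space of forms. Let $\theta_\alpha$ be the element of least norm in its closure.

\begin{Lemma}\label{lem-form}
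The form $\theta_\alpha$ is the differential of a harmonic map $Z \to \Hi$. If $\theta_\alpha=0$, then $\alpha$ has almost fixed points. Suppose $\lambda \in \Lambda$ and an affine isometry $\phi$ of $\Hi$, with linear part $\phi_0$, satisfy
\[ \alpha(\lambda a \lambda^{-1}) = \phi\, \alpha(a)\, \phi^{-1} \]
for all $a$ in a finite index subgroup $A_0$ of $A \cap \lambda^{-1}A\lambda$. Then $\theta_\alpha(\lambda e) = \phi_0\, \theta_\alpha(e)$ for every edge $e$.
\end{Lemma}

\begin{proof}
By reversibility, a form $\theta$ is orthogonal to $dh$ for all $\pi$-equivariant $h: Z \to \Hi$ if and only if it is divergence free, meaning $\sum_{z' \sim z} \theta(z,z')=0$ for all $z$. So $\theta_\alpha$ is the only divergence free form that is a limit of differentials of $\alpha$-equivariant maps. Such a limit sums to zero along cycles, which gives the first statement. If $df_k \to 0$, then $f_k(z)$ is a sequence of almost fixed points for any fixed $z$.

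The characterization of $\theta_\alpha$ shows that it does not change when $A$ is replaced by $A_0$. If $f$ is $A$-equivariant, then $\phi^{-1} \circ f \circ \lambda$ is $A_0$-equivariant. So $e \mapsto \phi_0^{-1}\theta_\alpha(\lambda e)$ satisfies the characterization for $A_0$, and equals $\theta_\alpha$.
\end{proof}

\section{A multiplicative ergodic theorem}\label{sec-MET}

The aim of this section is to prove Theorem \ref{thm-MET} and to derive two vanishing criteria from it. Throughout, $Z$ is a graph for $(\Lambda,A)$, and $\rho : \Lambda \to L$ is a homomorphism to a second countable tdlc group.

\subsection{The statement}

The following rules are immediate, the third by compactness.
\begin{enumerate}
\item[(R1)] $(P \mid Q') \leq (P \mid Q)$ if $Q' \leq Q$.
\item[(R2)] $(P \cap P' \mid Q) = (P \mid Q) + (P' \mid Q \cap P)$.
\item[(R3)] If $Q_n$ decreases to $Q$, then $(P \mid Q_n) = (P \mid Q)$ for large $n$.
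\end{enumerate}
The first two give the triangle inequality for compact open subgroups.

A \textbf{field} is a family $(K_z)_{z \in Z}$ of compact open subgroups of $L$ with $K_{az} = \rho(a)K_z\rho(a)^{-1}$ for $a \in A$. Fields exist because the groups $A_z$ are finite. For a closed subgroup $N$ of $L$, with Haar measure $\vol_N$, put
\[ \beta_N(z,z') = (K_z \mid N \cap K_{z'}) - (K_{z'} \mid N \cap K_z) = \log \frac{\vol_N(N \cap K_{z'})}{\vol_N(N \cap K_z)}. \]
Then $\beta_N(z,z'') = \beta_N(z,z')+\beta_N(z',z'')$, and $\beta_N$ is bounded on edges, uniformly in $N$.

Let $\Sub(L)$ be the compact space of closed subgroups of $L$, with the Chabauty topology. For each compact open subset $O$ of $L$, the set $\{N : N \cap O \neq \emptyset\}$ is clopen. Countably many of these sets separate the points of $\Sub(L)$.

\begin{Theorem}\label{thm-MET}
There is a Borel map $N : \Omega \to \Sub(L)$ with the following properties.
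\begin{enumerate}
\item $N(\sigma\omega)=N(\omega)$ and $N(\lambda\omega) = \rho(\lambda)N(\omega)\rho(\lambda)^{-1}$ for all $\omega \in \Omega$ and $\lambda \in \Lambda$.
\item For every field,
\[ \lim_{n \to \infty} \frac1n\, \E\, (K_{z_0} \mid K_{z_n}) = \E\, \beta_{N(\omega)}(z_0,z_1). \]
\end{enumerate}
\end{Theorem}

By the triangle inequality the limit does not depend on the field. We call it the \textbf{exponent} of $A$ in $L$ and denote it by $\chi$. The point of the theorem is that $N$ is equivariant under all of $\Lambda$, although fields are only equivariant under $A$.

\subsection{The proof of Theorem \ref{thm-MET}}

Fix a field. Given a path $\omega$, write $K_n = K_{z_n}$, and $K_I = \bigcap_{n \in I} K_n$ for an interval $I$. Put
\[ P(\omega) = \overline{\bigcup_{m \geq 0} K_{[m,\infty)}}. \]
The union is increasing, so $P(\omega)$ is a closed subgroup. The map $P$ is shift invariant and $A$-equivariant. It is Borel, since it is obtained from locally constant maps by two monotone limits.

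\begin{Lemma}\label{lem-one-field}
We have $\frac1n \E\,(K_0 \mid K_n) \to \E\, \beta_{P}(z_0,z_1)$.
\end{Lemma}

\begin{proof}
By additivity and stationarity,
\[ n\, \E\, \beta_P(z_0,z_1) = \E\,(K_0 \mid P \cap K_n) - \E\,(K_n \mid P \cap K_0). \]
So it suffices to prove the two estimates
\begin{align}
\E\,(K_0 \mid K_n) - \E\,(K_0 \mid P \cap K_n) &= o(n), \label{eq-one}\\
\E\,(K_n \mid P \cap K_0) &= o(n). \label{eq-two}
\end{align}
Let $c$ be the maximum of $(K_z \mid K_{z'})$ over adjacent vertices $z,z'$.

We have $K_{[n,\infty)} \leq P \cap K_n \leq K_n$. By (R2) and (R1), the difference $(K_{[0,n-1]} \mid Q) - (K_0 \mid Q)$ is a non-decreasing function of $Q$. Hence
\begin{align*}
0 \leq (K_0 \mid K_n) - (K_0 \mid P \cap K_n) &\leq (K_0 \mid K_n) - (K_0 \mid K_{[n,\infty)}) \\
&\leq (K_{[0,n-1]} \mid K_n) - (K_{[0,n-1]} \mid K_{[n,\infty)}) \\
&= \sum_{j=0}^{n-1} \Big( (K_j \mid K_{[j+1,n]}) - (K_j \mid K_{[j+1,\infty)}) \Big).
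\end{align*}
By stationarity the last sum has expectation $\varepsilon_1+\dots+\varepsilon_n$, where
\[ \varepsilon_i = \E\big[(K_0 \mid K_{[1,i]}) - (K_0 \mid K_{[1,\infty)})\big]. \]
The integrand lies in $[0,c]$ and tends to $0$ by (R3). So $\varepsilon_i \to 0$, which proves \eqref{eq-one}.

Now put $Q_j = P \cap K_j$. Since $K_j$ is open, the increasing union $\bigcup_m (K_j \cap K_{[m,\infty)})$ is dense in $Q_j$. It therefore meets each of the finitely many right cosets of $Q_j \cap K_{j+1}$ in $Q_j$. So there is a least integer $\tau_j \geq 1$ such that
\[ Q_j = (Q_j \cap K_{j+1}) \cdot (K_j \cap K_{[j+\tau_j,\infty)}). \]
The number $(K_n \mid Q)$ is the logarithm of the size of the $Q$-orbit of the base point of $L/K_n$. If $j+\tau_j \leq n$, the second factor above fixes that point, so its $Q_j$-orbit is contained in its $Q_{j+1}$-orbit. Thus $(K_n \mid Q_j) \leq (K_n \mid Q_{j+1})$ in that case. In all cases (R1) and (R2) give $(K_n \mid Q_j) \leq (K_n \mid Q_{j+1})+c$. As $(K_n \mid Q_n)=0$, stationarity yields
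\[ \E\,(K_n \mid Q_0) \leq c \sum_{j=0}^{n-1} \Prob(\tau_j > n-j) = c \sum_{i=1}^{n} \Prob(\tau_0 > i). \]
This proves \eqref{eq-two}, because $\tau_0$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-MET}]
Choose fields $(K^r_z)$, $r \geq 1$, such that for each $z$ the groups $K^r_z$ decrease to the trivial group. Let $P_r(\omega)$ be the subgroup defined above from the $r$-th field, and put
\[ N(\omega) = \bigcap_{r \geq 1} P_r(\omega). \]
This is a shift invariant Borel map.

Fix $\lambda \in \Lambda$ and $r \geq 1$. For each $z$, the inclusion
\[ \rho(\lambda)K^{r'}_z\rho(\lambda)^{-1} \leq K^r_{\lambda z} \]
holds when $r'$ is large. For given $r'$, the set of $z$ where it holds is invariant under $A \cap \lambda^{-1}A\lambda$. This group has finitely many orbits on $Z$, so one $r'$ works for all $z$. Then $\rho(\lambda)P_{r'}(\omega)\rho(\lambda)^{-1} \leq P_r(\lambda\omega)$. As $r$ is arbitrary, $\rho(\lambda)N(\omega)\rho(\lambda)^{-1} \leq N(\lambda\omega)$. The same argument for $\lambda^{-1}$ gives equality.

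Now fix any field $(K_z)$. Let $\beta$ and $\beta^r$ be the functions defined by $(K_z)$ and $(K^r_z)$. Then
\[ \beta^r_{P_r}(z_0,z_1) - \beta_{P_r}(z_0,z_1) = \psi(\sigma\omega)-\psi(\omega), \qquad \psi(\omega) = \log\frac{\vol_{P_r}(P_r \cap K^r_{z_0})}{\vol_{P_r}(P_r \cap K_{z_0})}. \]
The function $\psi$ is bounded and $A$-invariant, so this difference has expectation zero. By Lemma \ref{lem-one-field}, $\chi = \E\,\beta_{P_r}(z_0,z_1)$ for every $r$. Let $r \to \infty$, using (R3) and bounded convergence.
\end{proof}

\subsection{Vanishing of the exponent}

\begin{Proposition}\label{prop-almost-inv}
Suppose that $\chi=0$ and that $\rho(A)$ lies in the kernel of the modular function of $L$. Then the conjugation representation of $A$ on $L^2(L)$ has almost invariant vectors.
\end{Proposition}

\begin{proof}
Consider the Hilbert space of $A$-equivariant maps $f : Z \to L^2(L)$, with $\|f\|^2 = \E\,\|f(z_0)\|^2$. The Markov operator $M$ of the walk acts on it as a self-adjoint contraction that preserves positivity. Let $f(z)$ be the indicator function of $K_z$, normalized to have norm one. By Jensen's inequality and reversibility,
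\[ \langle M^n f,f\rangle = \E\, \exp\Big(-\tfrac12\big((K_0 \mid K_n)+(K_n \mid K_0)\big)\Big) \geq \exp\big(-\E\,(K_0 \mid K_n)\big) = e^{-o(n)}. \]
So $\|M\|=1$, and by positivity there are unit vectors $f_k$ with $\langle Mf_k,f_k\rangle \to 1$. Then $\|f_k(z)-f_k(z')\| \to 0$ for adjacent vertices, hence for all pairs $z,z'$. For fixed $z$, the vectors $f_k(z)$ are almost invariant and their norms tend to $1$.
\end{proof}

Here is the first criterion.

\begin{Proposition}\label{prop-vanish-one}
Let $K \leq L$ be a compact open subgroup and $H = \rho^{-1}(K)$. Suppose that every bounded harmonic function on $Z$ that is invariant under a finite index subgroup of $H$ is constant. Then $\chi=0$.
\end{Proposition}

\begin{proof}
Let $O \subset L$ be a compact open set, and $h(z) = \Prob_z(N(\omega) \cap O \neq \emptyset)$. Since $N$ is shift invariant, $h$ is harmonic. The set $O$ is normalized by an open subgroup of $K$. By equivariance of $N$, the function $h$ is invariant under a finite index subgroup of $H$, so it is constant. By L\'evy's zero--one law, $h(z_n)$ converges almost surely to the indicator of the event, so the constant is $0$ or $1$.

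It follows that there is a closed subgroup $N_0$ such that $N(\omega)=N_0$ almost surely, for every starting vertex. By equivariance, $\rho(\Lambda)$ normalizes $N_0$. Then $\beta_{N_0}$ is an $A$-invariant antisymmetric function on pairs of vertices. Reversibility gives $\chi = \E\,\beta_{N_0}(z_0,z_1)=0$.
\end{proof}

The second criterion uses a subgroup that fixes a vertex.

\begin{Proposition}\label{prop-vanish-two}
Let $\Gamma \leq \Lambda$ be a finitely generated subgroup fixing a vertex $o$ of $Z$. Put $J = \overline{\rho(\Gamma)}$ and $R = \Res(J)$. If $L = RK$ for some compact open subgroup $K$, then $\chi=0$.
\end{Proposition}

\begin{proof}
Let $\nu$ be the law of $N(\omega)$ under $\Prob_o$. It is invariant under conjugation by $\rho(\Gamma)$, hence by $J$. The map $N$ embeds $L^2(\Sub(L),\nu)$ in $L^2(\Omega,\Prob_o)$, equivariantly under $\Gamma$. Functions of finitely many coordinates are dense in the latter space, and they have finite $\Gamma$-orbits. Projecting orthogonally, we see that vectors with finite $\Gamma$-orbit are dense in $L^2(\nu)$. By Lemma \ref{lem-res}(\ref{res-fix}), $R$ acts trivially on $L^2(\nu)$. So $R$ normalizes every subgroup in the support of $\nu$. The walk from $o$ reaches each vertex with positive probability, so $R$ normalizes $N(\omega)$ for $\Prob$-almost every $\omega$.

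Let $N'$ be any closed subgroup normalized by $R$. By Lemma \ref{lem-res}(\ref{res-gen}), conjugation by $R$ preserves the Haar measure of $N'$. Since $L=RK$, each $K_z$ is conjugate under $R$ to a member of the finite set $\{kK_xk^{-1} : k \in K,\ x \in X\}$. Therefore $\beta_{N'}(z,z')$ is bounded independently of $z$, $z'$ and $N'$. Hence $n\chi = \E\,\beta_{N(\omega)}(z_0,z_n)$ is bounded, and $\chi=0$.
\end{proof}

\section{The intersection of two commensurated lattices}\label{sec-intersection}

In this section we show that, under the assumptions of Theorem \ref{thm-main}, the two lattices intersect in a large subgroup.

\subsection{Groups that are paradoxical at infinity}

\begin{Definition}\label{def-paradox}
A tdlc group $G$ is \textbf{paradoxical at infinity} if it acts continuously on a compact metric space $\overline{Y}$ with no invariant probability measure, and there is a point $o \in \overline{Y}$ such that, for each $s \in G$, the distance between $go$ and $gso$ tends to $0$ as $g \to \infty$ in $G$.
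\end{Definition}

The CAT(0) case of the next proof follows ideas of Adams and Ballmann \cite{AB}.

\begin{Proposition}\label{prop-geometric}
An almost simple group $G$ acting geometrically on a proper geodesic space $Y$ that is CAT(0) or hyperbolic is paradoxical at infinity.
\end{Proposition}

\begin{proof}
Take $\overline{Y} = Y \cup \partial Y$ and $o \in Y$. Sequences at bounded distance from each other have the same limit in $\partial Y$, so the condition on $o$ holds. An invariant probability measure $\mu$ gives no mass to $Y$, because the action is proper and $G$ is non-compact. Suppose there is one on $\partial Y$. We use Lemma \ref{lem-ss} and the cocompactness of $G^+$.

Assume $Y$ is hyperbolic. Then $G^+$ contains a loxodromic element $g$, and $\mu$ is supported on the two fixed points of $g$. So $G^+$ fixes one of them. The Busemann character at that point is a continuous homomorphism $G^+ \to \R$ that does not vanish on $g$; see \cite[\S3]{CCMT} for these facts. This is impossible.

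Assume $Y$ is CAT(0). We may suppose that $Y$ has no proper non-empty closed convex invariant subset. Let $b_\eta$ be the Busemann function of $\eta \in \partial Y$ that vanishes at $o$. The convex function $F = \int b_\eta\, d\mu(\eta)$ satisfies $F(gy) = F(y)+F(go)$. The homomorphism $g \mapsto F(go)$ is trivial on $G^+$, hence on $G$. So $F$ is invariant, and constant by minimality. Therefore $b_\eta$ is affine along geodesics for every $\eta$ in the support $S$ of $\mu$.

For $\xi,\eta \in S$ let $s(\xi,\eta)$ be the slope of $-b_\eta$ along a ray to $\xi$. It does not depend on the ray. So $s$ is continuous and $G$-invariant, and $s(\xi,\xi)=1$. Fix $\xi \in S$. The vector $s(\xi,\cdot) \in L^2(\mu)$ has a relatively compact orbit, so it lies in the closed span of finite dimensional subrepresentations. It is therefore fixed by $G^+$. The function
\[ F_\xi(y) = \int s(\xi,\eta)\, b_\eta(y)\, d\mu(\eta) \]
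then satisfies $F_\xi(gy)=F_\xi(y)+F_\xi(go)$ for $g \in G^+$. As before it is $G^+$-invariant, hence bounded. But its slope along a ray to $\xi$ is $-\int s(\xi,\eta)^2 d\mu(\eta) < 0$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem-gaps}
Let $p : G \to G'$ be a continuous surjective homomorphism of second countable tdlc groups, where $G'$ is paradoxical at infinity. Let $\Gamma$ be a cocompact lattice of $G$, and $\mu$ a symmetric probability measure on $\Gamma$ with finite generating support.
\begin{enumerate}
\item\label{gap-one} For every compact open subgroup $U'$ of $G'$, the operator defined by $\mu$ on $\ell^2(G'/U')$ has norm less than $1$.
\item\label{gap-two} Let $T$ be the operator defined by $\mu$ and the conjugation action on $\ell^2(G')$, where $G'$ is viewed as a discrete set. There is a compact set $Q \subset G'$ such that the compression of $T$ to $\ell^2(G' \setminus Q)$ has norm less than $1$.
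\end{enumerate}
\end{Lemma}

\begin{proof}
The group $\Gamma$ preserves no probability measure on $\overline{Y}$, since averaging over $G/\Gamma$ would give a $G'$-invariant one. If (\ref{gap-one}) fails, there are probability measures $m_k$ on $G'/U'$ that are asymptotically $\Gamma$-invariant in $\ell^1$-norm. Let $m$ be a $U'$-invariant probability measure on $\overline{Y}$. Any limit point of $\sum m_k(gU')\, g_*m$ is $\Gamma$-invariant, a contradiction.

If (\ref{gap-two}) fails, there are probability measures $m_k \in \ell^1(G')$, asymptotically invariant under conjugation by $p(\Gamma)$, whose supports leave every compact set. For $\gamma \in p(\Gamma)$, the distance between $\gamma u\gamma^{-1}o$ and $\gamma u o$ tends to $0$ as $u \to \infty$. So any limit point of the images of $m_k$ under $u \mapsto uo$ is $\Gamma$-invariant, again a contradiction.
\end{proof}

\subsection{The counting argument}

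\begin{Proposition}\label{prop-count}
Let $\Gamma,\Gamma'$ be cocompact lattices of a second countable compactly generated tdlc group $G$, each contained in the commensurator of the other. Let $p : G \to G'$ be a continuous surjective homomorphism to a second countable tdlc group that is paradoxical at infinity. Then $p(\Gamma \cap \Gamma')$ is infinite.
\end{Proposition}

\begin{proof}
Let $C = \langle \Gamma,\Gamma'\rangle$ and $\rho : C \to L = C \sch \Gamma'$. Conjugate lattices have the same covolume, so $[\Gamma' : \Gamma' \cap c\Gamma'c^{-1}] = [c\Gamma'c^{-1} : \Gamma' \cap c\Gamma'c^{-1}]$ for $c \in C$. Thus $L$ is unimodular.

A Cayley--Abels graph of $G$ is a graph for $(C,\Gamma)$, and every finite index subgroup of $\Gamma'$ is cocompact in $G$. By Proposition \ref{prop-vanish-one}, the exponent of $\Gamma$ in $L$ is zero. Let $\mu$ and $\nu$ be symmetric probability measures on $\Gamma$ and $\Gamma'$ with finite generating supports, and let $(\gamma_j)$ be the right $\mu$-random walk on $\Gamma$. By Proposition \ref{prop-almost-inv} and Lemma \ref{lem-conj}(\ref{conj-almost}),
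\[ \E\, [\Gamma' : \Gamma' \cap \gamma_{2n}\Gamma'\gamma_{2n}^{-1}]^{-1} = e^{-o(n)}. \]
Let $u \in \Gamma'$ have law $\nu^{*2m}$ and be independent of the walk. If $\Gamma_1 \leq \Gamma'$ has index $i$, then
\[ \nu^{*2m}(\Gamma_1) = \sum_{x \in \Gamma'/\Gamma_1} \nu^{*m}(x)^2 \geq 1/i. \]
Hence, uniformly in $m$,
\begin{equation}\label{eq-lower}
\Prob\big(\gamma_{2n}^{-1}u\gamma_{2n} \in \Gamma'\big) \geq e^{-o(n)}.
\end{equation}

Suppose that $p(\Gamma \cap \Gamma')$ has finite order $q$. We bound the same probability from above. Let $Q$ be the compact set given by Lemma \ref{lem-gaps}(\ref{gap-two}) for $\mu$, and $\kappa<1$ the norm of the compression. Let $\varrho<1$ be the norm of $\nu$ on $\ell^2(G'/U')$, for some compact open subgroup $U'$. Put $u_j = p(\gamma_j^{-1}u\gamma_j)$.

Cover $Q$ by $c$ left cosets of $U'$. If $u_j \in Q$, then $p(u)$ sends the point $p(\gamma_j)U'$ to one of $c$ points that depend only on $\gamma_j$. So $\Prob(u_j \in Q) \leq c\varrho^{2m}$ for each $j$.

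Let $D$ be the maximum of $|\Gamma s\Gamma/\Gamma|$ over $s$ in the support of $\nu$. Then $\Gamma u\Gamma$ is a union of at most $D^{2m}$ left cosets of $\Gamma$. Each of them meets $\Gamma'$ in at most one coset of $\Gamma \cap \Gamma'$. So the set $F_u = p(\Gamma u\Gamma \cap \Gamma')$ has at most $qD^{2m}$ elements. The event in \eqref{eq-lower} implies $u_{2n} \in F_u$. Given $u$, the sequence $(u_j)$ is the Markov chain of the operator $T$. The probability that $u_0,\dots,u_{2n}$ all avoid $Q$ and that $u_{2n}$ is a prescribed point is at most $\kappa^{2n}$. Altogether,
\[ \Prob\big(\gamma_{2n}^{-1}u\gamma_{2n} \in \Gamma'\big) \leq (2n+1)\,c\,\varrho^{2m} + q\,D^{2m}\kappa^{2n}. \]
Choose $\delta>0$ with $D^\delta\kappa<1$, and take $m = \lfloor \delta n\rfloor$. The right side decays exponentially in $n$, contradicting \eqref{eq-lower}.
\end{proof}

\section{The proofs of Theorems \ref{thm-main}, \ref{thm-intersection} and \ref{thm-T}}\label{sec-proofs}

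In this section $G$ is semisimple, $\Gamma$ is a cocompact lattice of $G$, and $C$ is a dense subgroup with $\Gamma \leq C \leq \Comm_G(\Gamma)$. We let $H$ be a commensurated subgroup of $C$. We may assume that $C$ is countable: replace it by a countable dense subgroup $C_0$ containing $\Gamma$ and a dense subgroup of $H$, and replace $H$ by $H \cap C_0$.

Let $\rho : C \to L = C \sch H$ be the completion, and $K$ the compact open subgroup with $\rho^{-1}(K)=H$. Put
\[ J = \overline{\rho(\Gamma)}, \qquad R = \Res(J). \]
Since $\Gamma$ is finitely generated, $J$ is compactly generated. It is commensurated by $\rho(C)$, so $R$ is normal in $L$ by Lemma \ref{lem-res}(\ref{res-normal}). Our goal is to show that $J$ is compact, and we treat $J/R$ and $R$ in turn.

\subsection{Compactness of $J/R$}

Let $B$ be the set of $c \in C$ such that $\{\gamma c\gamma^{-1} : \gamma \in \Gamma\}$ has relatively compact image in $L/R$. This is a subgroup of $C$. It is unchanged if $\Gamma$ is replaced by a commensurable subgroup, so it is normal in $C$.

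\begin{Proposition}\label{prop-cocompact}
If $B$ has non-trivial image in each factor of $G$, then $J/R$ is compact.
\end{Proposition}

\begin{proof}
The closure of $B$ is normal in $G$, so it contains $G^+$ by Lemma \ref{lem-ss}. Let $V$ be a compact open normal subgroup of $J/R$, and $\Delta$ its preimage in $\Gamma$. Then $\Gamma/\Delta \simeq (J/R)/V$. We show that this group is amenable and has property (T), and is therefore finite.

Let $c \in B$. As $\gamma$ ranges over $\Gamma \cap c^{-1}\Gamma c$, the elements $\gamma^{-1}c\gamma c^{-1}$ lie in $\Gamma$ and have relatively compact image in $J/R$. So they take finitely many values in $\Gamma/\Delta$. If $\gamma$ and $\gamma'$ give the same value, then $\gamma'\gamma^{-1}$ and $c\gamma'\gamma^{-1}c^{-1}$ agree modulo $\Delta$. Hence there is a finite index subgroup $\Gamma_c$ of $\Gamma$ such that
\begin{equation}\label{eq-central}
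c\gamma c^{-1} \in \Delta\gamma \qquad \text{for all } \gamma \in \Gamma_c.
\end{equation}
Let $Z$ be a Cayley--Abels graph of $G$, of degree $d$. The group $G^+$ has finitely many orbits on $Z$, so $G^+$-invariant harmonic functions are constant.

\emph{Amenability.} Let $f : Z \to \R$ be bounded, harmonic and $\Delta$-invariant, and let $c \in B$. By \eqref{eq-central}, $f(c\gamma x) = f(\gamma cx)$ for $\gamma \in \Gamma_c$ and $x \in Z$. Since $\Gamma_c$ has finitely many orbits, there is $r$ such that for each $z$ we have $f(cz)=f(y)$ for some $y$ within distance $r$ of $z$.

The martingale $f(z_n)$ converges in $L^1$, so $\E_z|f(z_{n+j})-f(z_n)| \to 0$ for each $j$. A vertex at distance $j$ from $z_n$ equals $z_{n+j}$ with conditional probability at least $d^{-j}$. Hence $\E_z|f(cz_n)-f(z_n)| \to 0$. As $f \circ c-f$ is harmonic, it vanishes. So $f$ is invariant under $B$, hence under $G^+$, and is constant.

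Now let $\Gamma/\Delta$ act affinely on a non-empty compact convex set $\mathcal{K}$ in a locally convex space. The $\Gamma$-equivariant maps $Z \to \mathcal{K}$ form a non-empty compact convex set, on which the Markov operator has a fixed point. Composing with linear functionals and using the above, we see that this fixed map is constant. Its value is a fixed point of $\Gamma/\Delta$.

\emph{Property (T).} Let $\alpha$ be an affine isometric action of $\Gamma$ on $\Hi$ that is trivial on $\Delta$. By \eqref{eq-central} and Lemma \ref{lem-form} with $\phi = \mathrm{id}$, we have $\theta_\alpha(ce) = \theta_\alpha(e)$ for all $c \in B$ and all edges $e$. The same then holds for all $c \in G^+$. Write $\theta_\alpha = df$ with $f$ harmonic. For $g \in G^+$ the function $f \circ g-f$ is constant, and this constant defines a continuous homomorphism $G^+ \to \Hi$. It is trivial by Lemma \ref{lem-ss}. So $f$ is $G^+$-invariant, hence constant, and $\theta_\alpha=0$. Thus $\alpha$ has almost fixed points, and $\Gamma/\Delta$ has property (T).
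\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-T}]
By Proposition \ref{prop-vanish-one}, applied to a Cayley--Abels graph of $G$, the exponent of $\Gamma$ in $L$ is zero. The group $\Gamma$ has property (T), so the modular function of $L$ is trivial on $\rho(\Gamma)$. By Proposition \ref{prop-almost-inv} and property (T), $\Gamma$ has a non-zero invariant vector in $L^2(L)$. By Lemma \ref{lem-conj}(\ref{conj-inv}), $J$ normalizes a compact open subgroup $K'$ of $L$. Then $R \leq K'$, so $R$ is compact.

Moreover $B$ contains $\rho^{-1}(K')$, which is commensurable with $H$. Its image in each factor of $G$ has closure that is cocompact or of finite covolume, so it is non-trivial. By Proposition \ref{prop-cocompact}, $J/R$ is compact. Hence $J$ is compact, and $\Gamma$ is virtually contained in $H$.
\end{proof}

\subsection{Compactness of $R$}

\begin{Proposition}\label{prop-last}
Suppose that $H$ is a cocompact lattice of $G$ and that $J/R$ is compact. Then $\Gamma$ and $H$ are commensurable.
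\end{Proposition}

\begin{proof}
Put $L_0 = RK$, an open subgroup of $L$, and $\Lambda = \rho^{-1}(L_0)$. Since $J/R$ is compact, $J \cap L_0$ has finite index in $J$. We replace $\Gamma$ by $\Gamma \cap \Lambda$, which does not change $R$. Then $L_0 = JK = \rho(\Gamma)K$, so $\Lambda = \Gamma H$. In particular $\Lambda$ is finitely generated and $L_0$ is compactly generated. If $\Lambda/\Gamma$ is finite, then $H$ is virtually contained in $\Gamma$ and we are done. So assume that it is infinite.

Let $U$ be a compact open subgroup of $G$, and $A = \Lambda \cap U$. We apply example (b) of \S\ref{sub-graphs} to both lattices. For $\Gamma$, it makes $Z = \Lambda/\Gamma$ a graph for $(\Lambda,A)$. For $H$, it shows that $A$ acts on $\Lambda/H = L_0/K$ with finite stabilizers and finitely many orbits. So $\rho|_A$ has finite kernel and $\rho(A)$ is a cocompact lattice of $L_0$.

\emph{The group $L_0$ has property (T).} Let $\alpha$ be a continuous affine isometric action of $L_0$ on $\Hi$, with linear part $\pi$. Let $\theta$ be the form on $Z$ attached to the action $\alpha \circ \rho$ of $A$. Lemma \ref{lem-form} with $\phi = \alpha(\rho(\lambda))$ gives
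\[ \theta(\lambda e) = \pi(\rho(\lambda))\,\theta(e) \qquad \text{for all } \lambda \in \Lambda. \]
The group $\Gamma$ fixes a vertex of $Z$, so it has finite orbits on edges. Hence each vector $\theta(e)$ has a finite $\rho(\Gamma)$-orbit. By Lemma \ref{lem-res}(\ref{res-fix}), $\theta$ takes values in the space $\Hi^R$ of $\pi(R)$-invariant vectors.

As $R$ is normal, $\alpha$ is the product of an action on $\Hi^R$ and an action on its orthogonal complement. The form $\theta$ is thus the one attached to the first of these actions. In that action $R$ acts by translations, hence trivially by Lemma \ref{lem-res}(\ref{res-gen}). So the action factors through the compact group $L_0/R$ and has a fixed point. It follows that $\theta=0$.

Therefore $\rho(A)$ has a sequence of almost fixed points $v_k \in \Hi$. Let $\mathcal{D}$ be a relatively compact Borel fundamental domain for $L_0/\rho(A)$, of measure one. The points $\int_{\mathcal{D}} \alpha(x)v_k\, dx$ are almost fixed by $L_0$, uniformly on compact sets. This proves that $L_0$ has property (T), and so does $A$.

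\emph{Conclusion.} By Proposition \ref{prop-vanish-two}, the exponent of $A$ in $L_0$ is zero. The group $L_0$ is unimodular because it has a lattice. By Proposition \ref{prop-almost-inv} and property (T), $A$ has a non-zero invariant vector in $L^2(L_0)$. By Lemma \ref{lem-conj}(\ref{conj-inv}), $\ell$ is bounded on $\rho(A)$, hence on $L_0$ by cocompactness. So $L_0$ has a compact open normal subgroup, which contains $R = \Res(J)$. Thus $R$ is compact, and so is $J$. This means that $\Gamma$ is virtually contained in $H$. As both are lattices, they are commensurable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intersection}]
Take $H=\Gamma'$. Let $V$ be a compact open normal subgroup of $J/R$. Its preimage $\Delta$ in $\Gamma$ is contained in $B$. The image of $\Gamma \cap \Gamma'$ in $J/R$ is relatively compact, so $\Gamma \cap \Gamma'$ is virtually contained in $\Delta$. Hence $B$ has non-trivial image in each factor of $G$. Now apply Propositions \ref{prop-cocompact} and \ref{prop-last}.
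\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\Gamma'$ be a cocompact lattice of $G$ that is a commensurated subgroup of $C$. Each factor of $G$ is paradoxical at infinity by Proposition \ref{prop-geometric}. By Proposition \ref{prop-count}, $\Gamma \cap \Gamma'$ has infinite image in each factor. So Theorem \ref{thm-intersection} applies.
\end{proof}

\section{Applications}\label{sec-applications}

\subsection{Commensurators and lattices in products}

\begin{proof}[Proof of Corollary \ref{cor-main}]
For the first statement, apply Theorem \ref{thm-main} with $C$ the common commensurator. If $g \in G$ normalizes $\Comm_G(\Gamma)$, then $\Gamma$ and $g\Gamma g^{-1}$ have the same commensurator. So they are commensurable, that is, $g \in \Comm_G(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-products}]
Let $K_i$ be a compact open subgroup of $E_i$, and $\Gamma_i$ its preimage in $\Lambda$. Then $\Gamma_i$ is a cocompact lattice of $G$ and is commensurated in $\Lambda$. By Theorem \ref{thm-main}, $\Gamma_1$ and $\Gamma_2$ are commensurable.

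Let $E$ be the closure of the image of $\Lambda$ in $E_1 \times E_2$. The preimage of $K_1$ in $E$ is the closure of the image of $\Gamma_1$, which is now compact. So the projection $E \to E_1$ is proper. It has dense image, so it is a quotient map with compact kernel. The same holds for $E \to E_2$. Let $W$ be the product of the two kernels and $W_i$ its image in $E_i$. Then $E_1/W_1 \simeq E/W \simeq E_2/W_2$.
\end{proof}

\subsection{Groups of automorphisms of trees and buildings}

For groups acting on trees, the assumption that the second subgroup is a lattice can be relaxed.

\begin{Corollary}\label{cor-trees}
Let $T$ be a locally finite tree and $G$ a closed, cocompact, almost simple subgroup of $\Aut(T)$. Let $\Gamma$ be a cocompact lattice of $G$, and let $C$ be a dense subgroup with $\Gamma \leq C \leq \Comm_G(\Gamma)$. Then every infinite, finitely generated, discrete, commensurated subgroup $H$ of $C$ is commensurable with $\Gamma$.
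\end{Corollary}

\begin{proof}
The group $H$ is finitely generated and has unbounded orbits. So it has a unique minimal invariant subtree, on which it acts cocompactly. This subtree is the union of the axes of the hyperbolic elements of $H$, so it depends only on the commensurability class of $H$. It is therefore invariant under $C$, hence under $G$. Thus $H$ is a cocompact lattice of $G$, and Theorem \ref{thm-main} applies.
\end{proof}

Suppose all vertices of $T$ have degree at least $3$. Then every closed non-compact subgroup of $\Aut(T)$ that is $2$-transitive on $\partial T$ is almost simple \cite[Propositions 1.2.1 and 3.1.2]{BMa}. This includes the closures of the projections of the lattices constructed in \cite{BMb}. In those examples one can take for $C$ the projection of the lattice, a finitely generated group to which the criteria of \cite{LBR} do not apply.

Finally, let $X$ be a thick, irreducible, locally finite, semi-regular right-angled building of non-spherical type. Its group of type-preserving automorphisms is simple \cite{Cap}. So are the universal groups whose local groups are transitive and generated by point stabilizers \cite{DSS}. All these groups act geometrically on the CAT(0) realization of $X$ \cite{Dav}. By Corollary \ref{cor-main}, in each of them a cocompact lattice with dense commensurator is determined by that commensurator among cocompact lattices, up to commensurability.

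\end{document}
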